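\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\XX}{\mathbf X}
\newcommand{\nn}{\mathbf n}
\newcommand{\LL}{\mathcal L}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\EE}{\mathcal E}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Minimal Laminations with Prescribed Singularities]
{Minimal Laminations of Euclidean Space with Prescribed Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a sequence of properly embedded minimal surfaces in $\RR^3$ whose limit lamination has exactly one singular point, and this singularity is not removable. More generally, we prescribe both the set where the curvatures blow up and the subset where the limit is singular. Any compact set of zero length can serve as both. Hence the Fundamental Singularity Conjecture of Meeks, P\'erez and Ros fails for every nonempty compact set to which it applies. The building block is a minimal lamination of $\RR^3$, without singularities, that has a nonflat leaf between two planar leaves.
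\end{abstract}

\maketitle

\section{Introduction}

Which sets can be singular for a limit of embedded minimal surfaces? Two sets are involved. One is the set $K$ where the curvatures blow up, away from which a subsequence converges to a minimal lamination. The other is the subset $S\subset K$ across which this lamination does not extend.

For disks in balls that exhaust $\RR^3$, Colding and Minicozzi \cite{CM2} proved that $S$ is empty. Meeks, P\'erez and Ros conjectured that small singular sets in $\RR^3$ are removable with no hypothesis on the topology. Their \emph{Fundamental Singularity Conjecture} \cite{MPR2} states that if $S\subset\RR^3$ is closed and has zero one-dimensional Hausdorff measure, then every minimal lamination of $\RR^3\setminus S$ extends to $\RR^3$. Their structure theorems address countable $S$. These build on work of Meeks and Rosenberg \cite{MR}, who showed that a minimal lamination of $\RR^3$ with more than one leaf consists of parallel planes and, possibly, nonflat leaves in the complementary slabs and half-spaces. Whether such nonflat leaves exist was left open.

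For surfaces in a bounded region, singular limits do occur. Colding and Minicozzi \cite{CM1} found disks with $K=S=\{0\}$, and Dean \cite{D} treated finite subsets of a line. In Khan's example \cite{Kh}, $K$ is a segment and $S$ is an endpoint. Hoffman and White \cite{HW} and Kleene \cite{Kl} realized every closed subset of a line as $K$; see \cite{MW,W} for curved sets. The simplest singular lamination of a ball is a stack of shrinking catenoids \cite[Example I]{MPR1}. These catenoids cross one another when they are prolonged, and the half-space theorem \cite{HM} rules out any stack of nonflat properly embedded surfaces in $\RR^3$.

In this paper we produce singular limits in the whole space. We show that a slightly perturbed piece of a small catenoid can be prolonged forever inside a thin slab, as a leaf of a lamination. Such slabs can then be stacked.

The prolongation alternates two operations. The first closes off a planar boundary curve with a flat cap, and attaches many small catenoids along the crease to balance the forces. The second replaces intersections by Scherk towers. Towers have large curvature, so they must stay out of the region that is already finished. The ends of the small catenoids cannot avoid that region, and the key point is to make them pass through it as \emph{disjoint} graphs.

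Attaching a family of surfaces along a boundary curve, and correcting periods by Runge approximation, are ideas from the theory of immersed minimal surfaces \cite{AFL}. Desingularization by towers follows Kapouleas \cite{Ka1}. Lemma \ref{l:tower} is a version of a general theorem that he announced and outlined in \cite{Ka2}. We give a proof, using an argument of Montiel and Ros \cite{MoR} for the linear estimate.

Theorem \ref{t:slab} supplies the building block, and Theorem \ref{t:main} is the main result.

\begin{Thm}\label{t:slab}
Let $W\subset\RR^3$ be an open horizontal slab and $P\subset\RR^2$ a closed rectangle. Let $M\subset W$ be a compact embedded minimal surface whose boundary is disjoint from $P\times\RR$. Then there is a minimal surface $\Sigma$, properly embedded in $W$, such that:
\begin{enumerate}
\item[(a)] $\Sigma\cup\partial W$ is a minimal lamination of $\RR^3$.
\item[(b)] Over $P$, the surface $\Sigma$ consists of an arbitrarily small perturbation of $M$ and of graphs that are arbitrarily small perturbations of the planes of $\partial W$.
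\end{enumerate}
\end{Thm}

When $M$ is a piece of a catenoid, this is a minimal lamination of $\RR^3$ with both flat and nonflat leaves.

\begin{Thm}\label{t:main}
Let $S\subset K$ be closed subsets of $\RR^3$, with $K$ nonempty, such that $x_3(S)$ contains no interior point of $\overline{x_3(K)}$. Then there are connected, properly embedded minimal surfaces $\Sigma_N\subset\RR^3$ and a minimal lamination $\LL$ of $\RR^3\setminus S$ such that:
\begin{enumerate}
\item[(a)] Every point of $K$ is a limit of points $p_N\in\Sigma_N$ with $|A_{\Sigma_N}|(p_N)\to\infty$.
\item[(b)] On compact subsets of $\RR^3\setminus K$, the $\Sigma_N$ have uniformly bounded curvature and converge to $\LL$.
\item[(c)] $\LL$ does not extend as a minimal lamination across any point of $S$.
\end{enumerate}
\end{Thm}

The choice $K=S=\{0\}$ gives an isolated non-removable singularity. The hypothesis also holds whenever $K=S$ is compact and has zero length, so the conjecture fails for each such nonempty set. A vertical segment $K$ with an endpoint $S$ gives the singular sets of \cite{Kh} in the whole space.

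In our examples every horizontal plane through $K$, with $S$ removed, is contained in $\LL$. For laminations with this property the hypothesis is necessary, since planes foliate the region where $x_3$ is interior to $\overline{x_3(K)}$.

\section{Notation}

We write $B_r(p)$ for balls in $\RR^3$, and $A$, $H$, $n$ for the second fundamental form, mean curvature and unit normal. A \emph{small perturbation} is one that can be made as small as we wish in any given $C^k$ norm. We use the standard fact that a closed union of disjoint minimal surfaces, complete within an open set and of locally bounded curvature, is a lamination of that set; see \cite[Appendix B]{CM2} and \cite[Section 1]{MR}.

A \emph{compact surface} is a minimal immersion $X:M\to\RR^3$ of a compact, possibly disconnected surface with piecewise smooth boundary, which extends to a slightly larger surface. We say that $\partial M$ \emph{misses} a compact convex set $Q$ if $X(\partial M)\cap Q=\emptyset$. We may then \emph{trim} $M$ to $X^{-1}(\Omega)$, where $\Omega$ is a slightly larger smooth convex body in general position. A \emph{double point} of $E\subset M$ is a point with the same image as another point of $E$.

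Let $L=\Delta+|A|^2$ be the Jacobi operator, acting on normal fields. By unique continuation, $L$ is surjective on a compact surface when no boundary condition is imposed. By the implicit function theorem, each finite-dimensional space of Jacobi fields is therefore tangent to a family of minimal immersions. Jacobi fields also take independent values at any two distinct interior points. Otherwise, by duality, a nonzero combination of the two Dirac masses would equal $Lu$ with $u$ compactly supported, which contradicts unique continuation.

\section{The Weierstrass representation}

We use the spinor form of the representation \cite{KS}. For $s,t\in\CC^2$ put
\[
\Phi(s,t)=\big(s_1t_1-s_2t_2,\ i(s_1t_1+s_2t_2),\ s_1t_2+s_2t_1\big),\qquad s^*=(-\bar s_2,\bar s_1).
\]
A \emph{spinor} on a Riemann surface is a pair of sections of a square root of the canonical bundle. If $s$ is a meromorphic spinor without zeros and the real periods vanish, then $X=\re\int\Phi(s,s)$ is a conformal minimal immersion away from the poles. Every oriented minimal surface arises in this way. We have
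\begin{equation}\label{e:alg}
s^{**}=-s,\qquad \Phi(s^*,s^*)=-\overline{\Phi(s,s)},\qquad \Phi(s,s^*)=|s|^2n(s).
\end{equation}
Here $n(s)$ is the unit normal. It identifies $\CC P^1$ with the sphere, and $n(s^*)=-n(s)$.

The first lemma describes a crease that is held in place by a row of catenoidal ends.

\begin{Lem}\label{l:row}
Let $0\ne\xi\in\CC^2$ and $0<\kappa<1$, and put $m=|\sin x|^2$ for $x\in\CC$. The immersion with spinor $\xi+\kappa\xi^*\cot x$ is injective on $\{m\ge1/2\}$ and on each component of $\{0<m\le1/2\}$. It has no double point on $\{m=1/2\}$.
\end{Lem}

\begin{proof}
After a similarity, $\xi=(1,0)$. With $x=u+iv$,
\[
X=\Big((1+\kappa^2)u+\frac{\kappa^2\sin2u}{2m},\ -(1-\kappa^2)v-\frac{\kappa^2\sinh 2v}{2m},\ \kappa\log m\Big).
\]
So it suffices to examine each level set of $m$. There $X_2$ has the sign of $-v$. Since $\cos 2u\ge1-2m$, we also have $dX_1/du\ge1-\kappa^2+\kappa^2/m>0$. This settles $m\ge1$.

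For $m=\sin^2u_0<1$, it shows that the level set maps to a row of embedded ovals of half-width $(1+\kappa^2)u_0+\kappa^2\cot u_0$. On $[\pi/4,\pi/2]$ this quantity increases strictly to half the period. Hence the ovals are disjoint for $1/2\le m<1$.
\end{proof}

The second lemma splits a pole in two. This replaces a catenoidal end by a whole catenoid, whose axis and size we can choose. Given $\kappa,\lambda,\mu>0$, $|\omega|=1$ and $h\ge0$, put $c=\kappa/(\pi(\lambda+\lambda^{-1}))$ and $w_0=c\mu\omega$. For $g_1,g_2\in\CC^2$ define
\begin{equation}\label{e:b}
b_1=c(\lambda g_1^*+\omega g_2),\qquad b_2=(1+h\mu)\frac\omega\lambda\, b_1^*+hw_0g_1 .
\end{equation}
The \emph{outside} of a catenoid is the side that does not contain its axis.

\begin{Lem}\label{l:pair}
\begin{enumerate}
\item[(a)] Let $h>0$, and let $g$ be holomorphic with $g(0)=g_1$ and $g(h^2w_0)=g_2$. If $s=hb_1/\zeta+hb_2/(\zeta-h^2w_0)+g(\zeta)$, then both residues of $\Phi(s,s)$ are real.
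\item[(b)] Let $h=0$ and $g_1=g_2=\xi\ne0$. Then $b_1+b_2=\kappa\xi^*/\pi$. The spinor $b_1/w+b_2/(w-w_0)$ defines a catenoid with neck radius $2\kappa|\xi|^2/(\pi\mu)$ and axis direction $n(\lambda\xi^*+\omega\xi)$. Its outward normal at $w=\infty$ is $n(\xi)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Substitution in \eqref{e:b} gives
\[
hg_1-\frac{b_2}{w_0}=-\frac{1+h\mu}{\lambda c\mu}\,b_1^*,\qquad hg_2+\frac{b_1}{w_0}=-\frac{\lambda}{c\mu}\,b_2^* .
\]
In both (a) and (b), the residues are therefore negative multiples of the real vectors $\Phi(b_i,b_i^*)$.

In (b) the Gauss map has degree one and opposite values at the two ends, so the surface is a catenoid. Its neck radius is the length of the residue. The sign of the residue shows that the end $w=0$ diverges in height in the direction of its normal $n(b_1)$. So the normal given by the spinor points inward, and at $w=\infty$ it equals $n(\xi^*)=-n(\xi)$.
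\end{proof}

\section{Proof of the Main Theorems}

We first state the two operations. For the first, let $X:M\to\RR^3$ be an oriented compact surface, $Q$ a compact convex set and $\Pi$ a plane. Suppose that a curve in $\partial M$ is mapped diffeomorphically onto a simple curve $\Gamma\subset\Pi$, along which $M$ meets $\Pi$ transversally. Let $D\subset\Pi$ be a disk bounded either by $\Gamma$ alone, or by $\Gamma$ and an arc disjoint from $Q$. Attaching $D$ along $\Gamma$ gives a creased surface $X:R=M\cup D\to\RR^3$.

\begin{Lem}\label{l:cap}
For every small $a_0>0$ there is a sequence of oriented compact surfaces $X_h:R_h\cup\bigcup_jN_j\to\RR^3$, with $h\to0$, as follows. The part $R_h$ is $R$ minus small disks centered on $\Gamma$, and $N_j$ is attached along the boundary of the $j$th disk, called its \emph{waist}. For small $h$:
\begin{enumerate}
\item[(a)] $X_h\to X$ uniformly on $R_h$, and smoothly away from $\Gamma$.
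\item[(b)] Each $N_j$ is embedded, and its boundary other than the waist misses $Q$. Uniformly in $j$, it approaches a catenoid through a point of $\Gamma$, truncated at a fixed large radius. The approach is smooth away from that point. The axis of the catenoid is normal to $\Pi$. Its neck radius and the distance from its center to $\Gamma$ are $O(a_0)$.
\item[(c)] Suppose that $X$ embeds a compact domain $E\subset R$ containing a neighborhood of $\Gamma$. Then $X_h$ embeds $E\cap R_h$, and no waist contains a double point of $(E\cap R_h)\cup\bigcup_jN_j$.
\item[(d)] Suppose that $\Gamma$ is an arc and that $P\subset\Pi\setminus\Gamma$ is a compact set given in advance. Then each $N_j$ consists of two graphs over $P$, and all these graphs are pairwise disjoint.
\end{enumerate}
\end{Lem}

\begin{Lem}\label{l:tower}
Let $X:M\to\RR^3$ be a compact surface whose boundary misses $Q$. Let $\Gamma_1,\Gamma_2\subset M$ be disjoint curves, either closed and interior, or arcs that end transversally on $\partial M$. Suppose that $X$ maps each diffeomorphically onto the same simple curve $\Gamma$, along which the two sheets cross transversally. Then there is a sequence of compact surfaces, with boundaries missing $Q$, in which a fixed small neighborhood of $\Gamma_1\cup\Gamma_2$ is replaced by an embedded surface. They converge smoothly to $X$ away from $\Gamma_1\cup\Gamma_2$, and the remaining part converges to $\Gamma$.
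\end{Lem}

Part (c) of Lemma \ref{l:cap} will allow us to apply Lemma \ref{l:tower} to one pair of embedded pieces at a time, so that triple points cause no difficulty. Part (d) will keep the curvature locally bounded.

\subsection{Proof of Lemma \ref{l:cap}}

\subsubsection{The crease}
An analytic parametrization $\gamma(\sigma)$ of $\Gamma$ extends to a conformal coordinate $\zeta=\sigma+it$ on each side. This makes $R$ a Riemann surface. Let $\hat R$ be $R$ with an open collar added.

If $\Gamma$ is closed, choose $\zeta$ so that $z=e^{i\zeta}$ maps $D$ to the unit disk, and let $\hat D$ be a slightly larger closed disk. If $\Gamma$ is an arc, let $\sigma$ range over an interval shorter than $\pi$, and let $\hat D\subset\hat R$ be a thin closed disk around a prolongation of $\Gamma$. Let $\chi(\sigma)$ and $\chi_0(\sigma)$ be cutoff functions on this prolongation, with $\chi_0=1$ near $R$ and $\chi=1$ near the support of $\chi_0$. In the closed case put $\chi=\chi_0=1$.

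The oriented tangent frames on the two sides differ by a rotation about $\gamma'$. Write its angle as $4\arctan\kappa(\sigma)$, where $0<\kappa<1$. By \eqref{e:alg},
\[
\Phi(\xi\mp i\kappa\xi^*,\xi\mp i\kappa\xi^*)=\Phi(\xi,\xi)+\kappa^2\overline{\Phi(\xi,\xi)}\mp2i\kappa|\xi|^2n(\xi).
\]
Hence, for one of the two orientations of $R$, the spinors on $\{\pm t\ge0\}$ have boundary values
\[
s^\pm=\xi\mp i\kappa\xi^* ,
\]
where $\xi(\sigma)$ is smooth and $n(\xi)$ bisects the two inward conormals. This relation fixes the relative sign of $s^\pm$, and so joins the two spin bundles across $\Gamma$. We write $s$ for the resulting piecewise holomorphic spinor.

One of the conormals lies in $\Pi$, so $n(\xi)$ is not normal to $\Pi$. We can therefore choose smooth $\lambda(\sigma)$ and $\omega(\sigma)$ for which the catenoid of Lemma \ref{l:pair}(b) has axis normal to $\Pi$. Choose $\mu(\sigma)$ so that its neck radius is
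\[
a(\sigma)=a_0\ \text{ if $\Gamma$ is closed},\qquad a(\sigma)=a_0e^{\sigma}\ \text{ if $\Gamma$ is an arc}.
\]
Let $C(\sigma,w)$ be this catenoid, translated so that $C(\sigma,\infty)=\gamma(\sigma)$. Its center is $\gamma+a\,e(\sigma)$, where $e$ is smooth and independent of $a_0$. It cuts $\Pi$ in a circle of radius $O(a_0)$ tangent to $\Gamma$. So for small $a_0$,
\begin{equation}\label{e:outside}
\Gamma\setminus\{\gamma(\sigma)\}\text{ lies strictly outside }C(\sigma,\cdot).
\end{equation}
We now fix $a_0$, and constants may depend on it.

\subsubsection{The spinor}
We use the Runge--Mergelyan theorem (see \cite[Chapter 1]{AFL}). It applies to a compact subset of $\hat R$ whose complement has no relatively compact component. It says that a continuous section on this set, holomorphic in its interior, is a uniform limit of global holomorphic sections.

For $\zeta'$ near the support of $\chi$ there is a meromorphic section $\mathcal K(\cdot,\zeta')$ of the spin bundle on $\hat R$, holomorphic in $\zeta'$ and with a single pole, such that
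\begin{equation}\label{e:kernel}
\mathcal K(\zeta,\zeta')-\frac1{2\sin((\zeta-\zeta')/2)}
\end{equation}
is holomorphic and as small as we wish near that support. Indeed, the second term is the Cauchy kernel $\sqrt{dz\,dz'}/(z-z')$. Cut it off outside a neighborhood of $\hat D$ and solve a $\bar\partial$-equation to make it global. The correction is holomorphic near $\hat D$. Truncate its Taylor series, approximate the monomials by global sections, and subtract.

By the Plemelj formulas,
\[
F_0=s-\frac1\pi\int\chi\kappa\,\xi^*(\sigma')\,\mathcal K(\cdot,\sigma')\,d\sigma'
\]
is holomorphic across $\Gamma$ where $\chi=1$. There, $\xi-F_0$ is the principal value of the term subtracted.

Let $h=2\pi/N$. Let $g=(g_1,g_2)$ be a pair of $\CC^2$-valued functions of $\sigma$, with $g(\sigma+2\pi)=-g(\sigma)$. Define $b_i(\sigma)$ by \eqref{e:b}, put $\zeta_1(\sigma)=\sigma$ and $\zeta_2(\sigma)=\sigma+h^2w_0(\sigma)$, and set
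\[
\mathcal S_\sigma[g]=h\sum_{\sigma'\in(\sigma+h\ZZ)/2\pi\ZZ}\ \sum_{i=1,2}\chi(\sigma')\,b_i(\sigma')\,\mathcal K(\cdot,\zeta_i(\sigma')).
\]
Subtract from $\mathcal S_\sigma[g]$ its principal parts at $\zeta_1(\sigma)$ and $\zeta_2(\sigma)$. Let $\mathcal R_hg(\sigma)$ be the pair of values of the remainder at these two points. For a holomorphic spinor $F$ on $\hat R$, we solve the real-linear equation
\begin{equation}\label{e:system}
g_i-\xi=\chi_0\big((F_0+F)\circ\zeta_i+(\mathcal R_hg)_i-\xi\big),\qquad i=1,2.
\end{equation}
By Lemma \ref{l:pair}(a), the spinor $s^\sigma=F_0+F+\mathcal S_\sigma[g]$ then has no real periods around its poles in $R$.

The main part of $\mathcal R_h$ is the discrete Hilbert transform
\[
\mathcal H_hf(\sigma)=-\sum_{k=1}^{N-1}\frac{h\,f(\sigma+kh)}{2\sin(kh/2)} .
\]
For half-integers $0<l<N$ it multiplies $e^{il\sigma}$ by $-i\pi(1-2l/N)$, and the multiplier has period $N$ in $l$. Thus $\|\mathcal H_h\|_{L^2\to L^2}\le\pi$. On a fixed smooth function, it differs from the principal value integral by $O(h)$ in every Sobolev norm.

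Replacing $\zeta_2$ by $\zeta_1$ changes the $k$th term of $\mathcal R_h$ by $O(h/k^2)$, for $0<|k|\le N/2$. So, up to an operator of norm $O(h)$, the two components of $\mathcal R_hg$ are equal. Each is $\mathcal H_h(\chi(b_1+b_2))$ plus the small contribution of \eqref{e:kernel}. When $g_1=g_2$ we have $b_1+b_2=\kappa g_1^*/\pi+O(h|g_1|)$. Since $\max\kappa<1$, the operator $\chi_0\mathcal R_h$ is within $O(h)$ of one that maps into the diagonal and is a uniform contraction there.

Hence $1-\chi_0\mathcal R_h$ has a uniformly bounded inverse on $L^2$. Its iterated commutators with $\partial_\sigma$ only differentiate the smooth coefficients, so they are uniformly bounded too. It follows that \eqref{e:system} has a solution, affine in $F$, with
\[
\|g_i-\xi\|_{C^k}\le C_k\big(h+\textstyle\sup_{\hat D}|F|\big)\qquad\text{for all }k .
\]

It remains to remove the periods on $H_1(R)$. Choose a graph in $R\setminus\hat D$ onto which $R$ deformation retracts. On it, $s^0=s+F+O(h+\sup_{\hat D}|F|)$. At each point the map $\re\Phi(s,\cdot):\CC^2\to\RR^3$ is onto. So there is a finite-dimensional real space of continuous spinors on the graph on which the derivative of the real period map is an isomorphism. Approximate a basis by global holomorphic spinors that are very small on $\hat D$, and let $F$ range over their span.

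The real periods of $s^0$ are then quadratic polynomials in $F$ with bounded coefficients. At $F=0$ they are $O(h)$ and have uniformly invertible derivative. They therefore vanish at some $F=O(h)$. Fix this $F$, put $s_h=s^0$, and let $X_h=\re\int\Phi(s_h,s_h)$ agree with $X$ at one point of each component, away from $\Gamma$.

\subsubsection{Proof of (a), (b) and (c)}
Put $\sigma_j=jh$. Away from $\Gamma$ we have $s_h=s+O(h)$. Near $\Gamma$, for $\pm t\ge0$ and $\operatorname{dist}(\zeta,h\ZZ)\ge h/10$,
\begin{equation}\label{e:near}
s_h(\zeta)=s^\pm(\zeta)+\kappa\xi^*(\sigma)\big(\cot(\pi\zeta/h)\pm i\big)+O(h).
\end{equation}
To see this, merge each pair of poles, at a total cost of $O(h)$, and compare the sum with the Cauchy integral. The density $b_1+b_2$ is $\kappa\xi^*/\pi+O(h)$ in $C^2$. Its value at $\sigma$ produces the cotangent term. The rest of the integrand has uniformly bounded variation, so its Riemann sum and its integral differ by $O(h)$.

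Let the $j$th waist be the oval $|\sin(\pi\zeta/h)|^2=1/2$ around $\sigma_j$. If $\Gamma$ is an arc, move its ends slightly so that they lie between waists. Integrating \eqref{e:near} gives $X_h=X+O(h)$ on $R_h$, which proves (a). It also shows that at scale $h$ the surface converges to the model of Lemma \ref{l:row}.

Let $N_j$ be the disk inside the waist, with neighborhoods of its two poles removed. Use there the coordinate $w=(\zeta-\sigma_j)/h^2$. The regular part of $s_h$ is bounded on $|\zeta-\sigma_j|\le h/2$ by \eqref{e:near}, and equals $\xi+O(h)$ at $\sigma_j$. Hence, with coefficients evaluated at $\sigma_j$,
\begin{equation}\label{e:inner}
hs_h=\frac{b_1}{w}+\frac{b_2}{w-w_0}+h\xi+O\big(h^2(1+|w|)\big).
\end{equation}
The $b_i$ are within $O(h)$ of their values in Lemma \ref{l:pair}(b). For large $|w|$, integration from the waist gives
\begin{equation}\label{e:neck}
X_h=C(\sigma_j,w)+\frac{2\kappa|\xi|^2}{\pi}\,h\log(h|w|)\,n(\xi)+O(h).
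\end{equation}

There are three regimes on $N_j$ as $h\to0$.
\begin{enumerate}
\item[(i)] If $w$ stays bounded, the limit is the catenoid minus its point on $\Gamma$.
\item[(ii)] If $|w|\to\infty$ and $h|w|\to0$, then $|X_h-\gamma(\sigma_j)|$ is comparable to $1/|w|$. At this scale the limit is a once-covered punctured plane.
\item[(iii)] If $h|w|$ stays away from zero, the limit at scale $h$ is one component of $\{0<m\le1/2\}$ in Lemma \ref{l:row}.
\end{enumerate}
All three limits are embeddings, and two points with the same image would appear in the same limit. So $N_j$ is embedded, and (b) follows.

Likewise, two points of $E\cap R_h$ with the same image are within $O(h)$ of each other in $R$. They would appear in a limit at scale $h$, which is a plane or the part $\{m\ge1/2\}$ of the model. So $E\cap R_h$ is embedded.

Finally, suppose that along a sequence $h\to0$ some point of $N_j$ has the same image as a point of another waist. In regime (i) this contradicts \eqref{e:outside}, and in regime (iii) it contradicts Lemma \ref{l:row}. In regime (ii), \eqref{e:neck} and Lemma \ref{l:pair}(b) place the point inside $C(\sigma_j,\cdot)$, at a depth much larger than $h$. But all waists lie within $O(h)$ of $\Gamma$, so this also contradicts \eqref{e:outside}. This proves (c).

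\subsubsection{Proof of (d)}
Take $\Pi=\{x_3=0\}$. Over $z\in P$, the two sheets of $C(\sigma,\cdot)$ have heights
\[
f_\pm(\sigma,z)=a\,e_3(\sigma)\pm a\operatorname{arccosh}\big(|z-\gamma-a\,(e_1,e_2)|/a\big),
\]
where $e=(e_1,e_2,e_3)$. Since $a'=a$, both $f_\pm$ and $\partial_\sigma f_\pm$ equal $\pm a\log(1/a)+O(a)$, with constants independent of $a_0$. If $a_0$ was chosen small, then $f_+>0>f_-$ and both are strictly monotone in $\sigma$. So it suffices to place the $N_j$ in a family that converges to $C(\sigma,w)$ together with its first derivatives.

For $w$ in a compact set avoiding the poles, let
\[
Y_h(\sigma,w)=\re\int_{\sigma+ih}^{\sigma+h^2w}\Phi(s^\sigma,s^\sigma)\,d\zeta .
\]
The estimates above hold for every phase $\sigma$, so $Y_h\to C(\sigma,w)-\gamma(\sigma)$. A $\sigma$-derivative of $s^\sigma(\sigma+\zeta)$ falls on $g$ or on the smooth coefficients. So each such derivative, of any order, is $O(1+h/|\zeta|)$ along the path, on which $|\zeta|\ge ch^2$. Thus $Y_h$ is bounded in $C^2$ and converges in $C^1$.

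Now $N_j$ is parametrized by $p_j+Y_h(\sigma_j,\cdot)$, where $p_j=X_h(\sigma_j+ih)$. Integrating \eqref{e:near} over one period gives $p_{j+1}-p_j=h\gamma'(\sigma_j)+O(h^2)$. If $p(\sigma)$ interpolates the $p_j$ linearly, then $p(\sigma)+Y_h(\sigma,w)$ is the required family. \qed

\subsection{Proof of Lemma \ref{l:tower}}
If $\Gamma$ is an arc, we start on a slightly larger surface and give up a thin collar finitely many times. If $\Gamma$ is closed, we shrink $M$ slightly so that $\partial M$ is smooth and $L$ has no Dirichlet kernel. This is possible by strict monotonicity of eigenvalues.

\subsubsection{Scherk towers}
For $0<\beta<\pi/2$ the tower $T_\beta$ is the embedded minimal surface
\[
\cos^2\beta\cosh(x_1/\cos\beta)-\sin^2\beta\cosh(x_2/\sin\beta)=\cos x_3 .
\]
We recall its properties from \cite[Section 2]{Ka1}. It is symmetric in the coordinate planes, and it has four wings in the directions $\nu_k=(\pm\cos\beta,\pm\sin\beta,0)$. Each wing is a graph over a vertical half-plane, with normal $n^k$, of a constant plus $O(e^{-d})$. Here $d$ is the distance along $\nu_k$.

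The Gauss map takes the quotient by the period $2\pi$ conformally onto the sphere minus four points of the equator. The planes $x_3\in\pi\ZZ$ cut the tower into \emph{half-periods}, which are mapped onto hemispheres. The vertical component $n_3$ of the normal is comparable to $e^{-d}\sin x_3$.

Parametrize the quotients, smoothly in $\beta$ and compatibly with the symmetries, by one surface $\mathbb T$. Write the parametrization as $Y_\beta+(0,0,\tau)$, where $\tau:\mathbb T\to\RR/2\pi\ZZ$ is fixed and $Y_\beta:\mathbb T\to\RR^3$. We arrange that $\tau=x_3$ on the wings and on the curves $x_3\in\pi\ZZ$, and that $d$ is independent of $\beta$. Let $\chi$ now be a cutoff function on $\mathbb T$, supported on the wings and equal to $1$ far out. Call a function \emph{decaying} if each of its derivatives, including those in the parameters, is $O((1+d)^Ce^{-d})$ for some $C$.

\subsubsection{Approximate solutions}
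Parametrize $\Gamma$ by $\gamma(\sigma)$, with period $2\pi$ if it is closed, and put $\ell=|\gamma'|$. At each $\sigma$ use a frame in which $\gamma'$ is vertical and the four conormals are the $\nu_k$ for some $\beta(\sigma)$. Choose the parametrization so that $J_0=\ell^2\int_{\mathbb T}n_3^2\,dA$ is constant.

Let $\hat M$ be $M$ cut along $\Gamma_1\cup\Gamma_2$. On its four collars take coordinates $(\sigma,t)$, $0\le t\le t_0$, with $X=\gamma$ and $\partial_tX=\ell\nu_k$ at $t=0$. For $y\in\mathbb T$ with $\ep d\le t_0$, consider maps
\begin{equation}\label{e:ansatz}
\XX(\sigma,y)=(1-\chi)\gamma_\ep(\sigma)+\chi X_\ep(\sigma,\ep d)+\ep Z_\ep(\sigma,y).
\end{equation}
Here $\gamma_\ep$, $X_\ep:\hat M\to\RR^3$ and $Z_\ep$ are polynomials in $\ep$, with $\gamma_0=\gamma$, $X_0=X$ and $Z_\ep$ decaying. Initially we choose them so that $\XX=\gamma+\ep\ell Y_\beta+O(\ep^2)$ on compact sets. The constant offsets of the wings go into the $\ep$-term of $X_\ep$.

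For $\ep=1/N$ and $\phi\in\RR/2\pi\ZZ$, restrict $\XX$ to the leaf $\sigma/\ep-\tau=\phi$. Cut off $Z_\ep$ near $t=t_0$, at an exponentially small cost, and continue by $X_\ep$. This gives a surface $\Sigma=\Sigma_{\ep,\phi}$. If the $\Gamma_i$ are one-sided, the frame returns rotated by $\pi$. We then glue the copies of $\mathbb T$ at $\sigma=0$ and $\sigma=2\pi$ by this half-turn, and nothing else changes.

Differentiation along a leaf is $d_y+\ep\,d\tau\,\partial_\sigma$. Hence the leafwise derivatives of $\XX/\ep$ are smooth down to $\ep=0$, where they are those of $\ell T_\beta$. On the wings they differ from those of $X_\ep/\ep$ by decaying terms. Therefore
\[
\ep H(\XX)=\ep\chi H(X_\ep)+G_\ep ,
\]
where $G_\ep$ is smooth in $\ep$, is decaying, and vanishes at $\ep=0$. The normal velocity of $\Sigma_{\ep,\phi}$ with respect to $\phi$ is $\ep v$, where
\begin{equation}\label{e:v}
v=\ell n_3+\ep\cdot(\text{decaying}).
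\end{equation}

Let $\nn$ be the normal of the leaves. Consider the $2$-form $\alpha=\frac12\nn\cdot(d\XX\times d\XX)$ in the variables $(\sigma,y)$, and put $J_\ep(\sigma)=\ep^{-2}\int_{\{\sigma\}\times\mathbb T}\alpha$. The integrand is decaying. At $\ep=0$ we get $\ell^2\int(1-\nabla\tau\cdot\nabla x_3)\,dA$. This equals $J_0$, because $x_3$ is harmonic and $x_3-\tau$ has compact support.

We claim that for each $m\ge1$ the data can be chosen so that
\begin{equation}\label{e:order}
H(X_\ep)=O(\ep^m),\qquad G_\ep=\Lambda_\ep(\sigma)n_3+\ep^m(\text{decaying}),\qquad J_\ep'=O(\ep^m),
\end{equation}
with $\Lambda_\ep$ a polynomial in $\ep$. This holds for $m=1$. We pass from $m$ to $m+1$ by three corrections.

\emph{First correction.} Let $U$ be a normal field, smooth on $\hat M$ and continuous on $M$, such that $LU$ cancels the $\ep^m$-term of $H(X_\ep)$. The jumps of its conormal derivative along the $\Gamma_i$ can be prescribed freely. To see this, subtract a field that has these jumps and solves the equation to infinite order on both sides, and then solve on $M$.

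Choose a vector field $V$ on $\hat M$ with normal part $U$ and with one common value $a(\sigma)$ on the four cuts. Add $\ep^mV$ to $X_\ep$ and $\ep^ma$ to $\gamma_\ep$. With $L_T$ the Jacobi operator of the tower, the $\ep^m$-term of $G_\ep$ changes by
\begin{equation}\label{e:gV}
g_V=\ell^{-2}L_T\big((x_3a'+\chi d\,\partial_tV|_{t=0})\cdot n\big).
\end{equation}

Let $e$ be a horizontal vector. The term $L_T(x_3a'\cdot n)=2\nabla x_3\cdot\nabla(a'\cdot n)$ is orthogonal to $e\cdot n$. This follows from the reflection in $x_3$ when $a'$ is horizontal, and from the half-turn when $a'$ is vertical. Green's formula then gives
\begin{equation}\label{e:flux}
\int_{\mathbb T}g_V\,(e\cdot n)\,dA=2\pi\ell^{-2}\sum_k(\partial_tV\cdot n^k)(e\cdot n^k).
\end{equation}
The terms involving $\partial_tn$ cancel between opposite collars. So the sum is the product of $e$ with the sum of the two jumps of $U$, regarded as normal vectors. By transversality, we can choose the jumps to make the $\ep^m$-term of $G_\ep$ orthogonal to $n_1$ and $n_2$.

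\emph{Second correction.} Absorb a multiple of $n_3$ into $\Lambda_\ep$, so that the remaining term $f$ is also orthogonal to $n_3$. Under the Gauss map, $L_Tu=-\ell^2f$ becomes an equation for $\Delta+2$ on the sphere. Its right side is in $L^p$ for $p<2$ and is orthogonal to the kernel. So it has a bounded solution, smooth in $\sigma$. By Fourier series, $u$ is a constant plus a decaying function on each wing. Add $\ep^{m+1}un$ to $\XX$, putting the constants into $X_\ep$ and the rest into $Z_\ep$. The first two conditions in \eqref{e:order} now hold for $m+1$.

\emph{Third correction.} Form the initial map \eqref{e:ansatz} for the parametrization $\gamma(\sigma+r\,b(\sigma))$, and differentiate at $r=0$. Add $\ep^m$ times the result to $\XX$. The $\ep^m$-terms of $H(X_\ep)$, $G_\ep$ and $J_\ep$ change by the $r$-derivatives of their values at $\ep=0$. These are $0$, $0$ and $2b'J_0$. A suitable $b$, periodic if $\Gamma$ is closed, makes the $\ep^m$-term of $J_\ep$ constant. This proves the claim.

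The term $\Lambda_\ep$ vanishes automatically. Direct differentiation gives $d\alpha=\pm\ep vH\,dA_\Sigma\wedge d\phi$. Apply Stokes' theorem between two values of $\sigma$. There is no lateral contribution, since $\XX$ is independent of $\tau$ at $t=t_0$. By \eqref{e:v} and \eqref{e:order},
\[
\ep J_\ep'=\pm\Lambda_\ep\,\ell J_0\,(1+O(\ep))+O(\ep^m).
\]
So $\Lambda_\ep=O(\ep^m)$. After renaming $m$, we have $H=O(\ep^m)$ on $\Sigma$, together with three derivatives in all variables including $\phi$. In particular $Lv=O(\ep^{m-1})$. Here $m$ is fixed and as large as we wish.

\subsubsection{The linear estimate}
Let $\|\cdot\|$ be the norm of $L^2(\Sigma)$. We claim that, uniformly for small $\ep$,
\begin{equation}\label{e:linear}
\|u\|\le C\|Lu\|.
\end{equation}
In the closed case, $u$ is to vanish on $\partial\Sigma$ and be orthogonal to $v$. In the case of an arc, it is to vanish on a fixed collar of $\partial\Sigma$. Suppose instead that $\|u\|=1$ and $\|Lu\|\to0$ along a sequence $\ep\to0$. Write $\QQ(u,w)=\int(\nabla u\cdot\nabla w-|A|^2uw)$ and $\QQ(u)=\QQ(u,u)$.

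\emph{Splitting $u$.} Let $\psi$ cut off the wings at $d=m\log(1/\ep)$, so that $L(\psi v)=O(\ep^{10})$. By \eqref{e:v}, the zero set of $v$ on the support of $\psi$ consists of perturbations $\mathcal C_j$ of the level sets $\tau=j\pi$, of size $O(\ep(1+d)^C)$. We use these as the boundaries of the half-periods of $\Sigma$. Let $\varphi_j$ equal $\psi v$ between $\mathcal C_{j-1}$ and $\mathcal C_j$, and zero elsewhere. For $\varphi=\sum c_j\varphi_j$, integration by parts gives
\begin{equation}\label{e:pressure}
\QQ(\varphi,w)=\sum_j(c_j-c_{j+1})I_j(w)+O\big(\ep^{10}\max|c_j|\,\|w\|\big),
\end{equation}
where $I_j(w)=\int_{\mathcal C_j}w\psi\,\partial_\nu v$.

Fix a small $\delta$. Take cutoff functions with $\eta^2+\bar\eta^2=1$, where $\eta=1$ for $t\le\delta/2$ and $\eta=0$ for $t\ge\delta$. Divide $\{t\le\delta\}$ into periods $\mathcal P_i$, each made of two half-periods. After scaling by $1/(\ep\ell)$, identify each with part of a period of a tower. The metrics differ by at most $C\min\{\delta,\ep(1+d)^C\}$, and the functions $|A|^2$ differ by $O(\ep e^{-d/2}+\ep^2)$.

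Write $u=\tilde u+\varphi$, with the $c_j$ chosen so that $\eta\tilde u$ has mean zero on the hemisphere corresponding to each half-period. Then $\|\varphi\|\le C$ and $|c_j|\le C/\ep$. Since $\varphi$ vanishes on the $\mathcal C_j$, \eqref{e:pressure} gives
\begin{equation}\label{e:Qsmall}
\QQ(\tilde u)=\QQ(u,\tilde u-\varphi)+\QQ(\varphi)\le C(\|Lu\|+\ep).
\end{equation}

\emph{An energy bound.} The Neumann eigenvalues of a hemisphere are $0,2,2,6,\dots$, and $n_1,n_2$ span the eigenspace for $2$. On each half-period, the index form of the tower therefore controls $\eta\tilde u$ modulo $n_1,n_2$. The coefficients on the two halves of $\mathcal P_i$ can be compared along their common boundary. Thus on $\mathcal P_i$ we can write
\[
\eta\tilde u=a_i\cdot n+r_i ,
\]
where $a_i$ is horizontal and the index form of the tower is at least $c|r_i|_1^2$. Here $|\cdot|_1$ is the $H^1$ norm in the spherical metric.

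Put $\EE=\sum|r_i|_1^2+\int|\nabla(\bar\eta\tilde u)|^2$. We have $\QQ(\tilde u)=\QQ(\eta\tilde u)+\QQ(\bar\eta\tilde u)+O(\|\tilde u\|^2)$. For small $\delta$, the comparison of metrics gives
\[
c\,\EE\le\QQ(\tilde u)+C\ep\sum|a_i|^2+C\|\tilde u\|^2 .
\]
By the Cauchy--Schwarz inequality, in the scaled metric on a wing,
\begin{equation}\label{e:trace}
\int_{d_0\le d\le d_0+1}r_i^2\le C(1+d_0)|r_i|_1^2 .
\end{equation}
Integrate $(a_i\cdot n)^2$ over $\rho\le t\le2\rho$ on two wings with independent normals. This yields $\ep\sum|a_i|^2\le C\rho^{-1}\|\tilde u\|^2+C\rho\,\EE$. Fixing a small $\rho$ and using \eqref{e:Qsmall}, we get
\begin{equation}\label{e:energy}
\EE+\ep\sum|a_i|^2\le C\theta^2,\qquad\text{where }\theta^2=\|\tilde u\|^2+\|Lu\|+\ep .
\end{equation}

Next apply \eqref{e:pressure} to a bump function $w_j$ of scale $\ep$ at a central point of $\mathcal C_j$, with $|I_j(w_j)|\ge c$. Since $a_i\cdot n$ solves the Neumann problem on the tower, each period that meets the bump contributes $O(|r_i|_1+\ep|a_i|)$ to $\QQ(\tilde u,w_j)$. Also $\sum\QQ(u,w_j)^2\le C\ep^2\|Lu\|^2$. Hence
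\begin{equation}\label{e:jumps}
\sum(c_j-c_{j+1})^2\le C\theta^2 .
\end{equation}

\emph{The limit.} By \eqref{e:energy}, a subsequence of $\tilde u/\theta$ converges away from the cuts, weakly in $H^1$ and strongly in $L^2$, to a normal field $U\in H^1(\hat M)$. By \eqref{e:trace}, the integral of $\tilde u^2/\theta^2$ over $\{t\le\rho\}$ is $O(\rho)$. So $\|\tilde u\|/\theta\to\|U\|$.

On opposite wings, $\tilde u\,\nn$ has the same main part $(a_i\cdot n^k)n^k$. By \eqref{e:trace}, the mean square of the difference between the values of $U$ on opposite collars, over $\rho\le t\le2\rho$, is $O(\rho)$. Thus $U\in H^1(M)$.

Let $U'$ be a smooth normal field of compact support in $M$. Choose $V$ and $a$ for it as in the first correction, and put $w=\nn\cdot((1-\chi)a+\chi V)$. The linearization that gave \eqref{e:gV} shows that
\[
Lw=\chi\,LU'+\ep^{-1}g_V+O(\ep+e^{-d/2}).
\]
The last term tends to zero in $L^2(\Sigma)$. Since $U'$ has no jumps, \eqref{e:flux} shows that $g_V$ is orthogonal to $n_1$ and $n_2$. So the integral of $\tilde u$ against the middle term is at most
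\[
C\ep\sum(|r_i|_1+\ep|a_i|)+o(\theta)=o(\theta).
\]

On a symmetry curve of the tower, $\int(a\cdot n)\partial_\nu n_3=0$, by the half-turn and the vanishing of $n_3$. So $I_j(w)=O(\ep)$, and \eqref{e:pressure} and \eqref{e:jumps} give $\QQ(\varphi,w)=o(\theta)$. Finally, $\QQ(u,w)=O(\|Lu\|)=o(\theta)$. Together these give $\int_MU\cdot LU'=0$.

Thus $U$ is a Jacobi field on $M$. In the closed case it vanishes on $\partial M$, and in the case of an arc it vanishes near $\partial M$. Either way $U=0$. Hence $\|\tilde u\|=o(\theta)$, and so $\theta\to0$.

By \eqref{e:jumps}, any two $c_j$ differ by $O(\ep^{-1/2}\theta)$. As $\|v\|^2$ is comparable to $\ep$, this gives $\|u-c_j\psi v\|\to0$ for any choice of $j$. In the closed case this contradicts $u\perp v$. For an arc it contradicts the vanishing of the $c_j$ near the ends. This proves \eqref{e:linear}.

\subsubsection{Exact solutions}
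For an arc, \eqref{e:linear} and duality give a right inverse of $L$ away from a collar, bounded in $L^2$. By interior Schauder estimates, its norm from $C^{0,1/2}$ to $C^{2,1/2}$ on a slightly smaller domain is $O(\ep^{-C})$, with $C$ independent of $m$. The quadratic terms in the mean curvature of a normal graph obey a bound of the same kind. Multiply the error and the quadratic terms by a cutoff function supported in that domain. For large $m$, the contraction principle gives a normal graph of size $O(\ep^{m-C})$ that is minimal where the cutoff equals $1$.

For a closed curve, consider the compression of the Dirichlet operator $L$ to $v^\perp$. It is self-adjoint. It is uniformly invertible, by \eqref{e:linear} and the smallness of $Lv$. The same contraction argument gives a unique small $u_\phi\perp v$, vanishing on the boundary, whose graph has mean curvature $c(\phi)v$ for a constant $c(\phi)$. Both $u_\phi$ and its derivative in $\phi$ are $O(\ep^{m-C})$.

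These graphs all have the same boundary, and their area is a periodic function of $\phi$. Its derivative is $\pm c(\phi)\,\ep\|v\|^2(1+o(1))$. At a maximum of the area, $c(\phi)=0$ and the graph is minimal.

In both cases the part $t\le t_0$ is embedded, if $t_0$ is small. Indeed, at distance $O(\ep)$ from $\Gamma$ it converges after scaling to a tower. Further out it consists of four graphs within $O(\ep)$ of the four disjoint collars. \qed

\subsection{Prolonging an embedded surface}

\begin{Cor}\label{c:resolve}
Let $M$ be a compact surface whose boundary misses $Q$. Let $E=E_0\cup\dots\cup E_m\subset M$ be a union of embedded compact domains with disjoint interiors. Suppose that their frontiers in $M$ contain no double point of $E$. Then, after trimming, $M$ can be changed into a compact surface whose boundary misses $Q$ and in which $E$ has become embedded. Arbitrarily small neighborhoods of the double points of $E$ are replaced by pieces arbitrarily near their images, and the rest undergoes a small perturbation.
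\end{Cor}

\begin{proof}
The pairs of distinct points in $E_0\times E_1$ with the same image form a compact set that avoids the frontiers. By the facts on Jacobi fields in Section 2 and Sard's theorem, a small minimal perturbation of $M$ makes these intersections transverse. Since $E_0$ and $E_1$ are embedded, after trimming they meet in finitely many disjoint simple curves, which are closed or end on $\partial M$.

Apply Lemma \ref{l:tower} to each curve in turn, ignoring any other sheets that cross it. Then $E_0\cup E_1$ becomes one embedded domain. The curves are at positive distance from the images of the frontiers, so the hypothesis persists. Now use induction on $m$.
\end{proof}

\begin{Cor}\label{c:extend}
Let $M$ be an embedded compact surface.
\begin{enumerate}
\item[(i)] Let $Q$ be a box such that $\partial M$ misses $Q\cap\{x_1\le0\}$. Then there is an embedded compact surface $M'$ whose boundary misses $Q$, and which is a small perturbation of $M$ near $Q\cap\{x_1\le0\}$.
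\item[(ii)] Let $P'$ be a rectangle with sides parallel to the axes, and let $P=P'\cap\{x_1\le0\}$. Suppose that $M\subset\{|x_3|<1\}$ and that $\partial M$ is disjoint from $P\times\RR$. Then there is an embedded compact surface $M'\subset\{|x_3|<1\}$ whose boundary is disjoint from $P'\times\RR$. Over a neighborhood of $P$, it consists of a small perturbation of $M$ and finitely many graphs that are small perturbations of the planes $x_3=\pm1$.
\end{enumerate}
\end{Cor}

\begin{proof}
(i) Choose a smooth convex body $\Omega$ slightly larger than $Q$ and a small $\delta>0$, both in general position, so that $\partial M$ misses $\Omega\cap\{x_1\le\delta\}$. Restrict $M$ to this convex set. It is then orientable.

It meets the face $x_1=\delta$ in disjoint simple curves and arcs. Fix a boundary point of the face that is on none of them. Each curve cuts off a disk that does not contain this point, and these disks are nested or disjoint. Cut the sheet through each curve at its own level of $x_1$, slightly below $\delta$, and attach the corresponding flat disk. If inner disks are given lower levels, the creased surface is embedded.

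Perform these cuts one at a time, from the lowest level up, and apply Lemma \ref{l:cap} after each. Choose the constants $a_0$ so small that the pieces attached along different curves lie in disjoint slabs in $\{x_1>\delta/2\}$. We obtain an oriented surface
\[
M''=E_0\cup E_1\cup\dots\cup E_m ,
\]
where $E_0$ is the main part and the other $E_i$ are the attached pieces. Its boundary misses $Q$. By Lemma \ref{l:cap}(b) and (c), each $E_i$ is embedded and no waist contains a double point. There are no double points near $\{x_1\le0\}$. Corollary \ref{c:resolve} now gives $M'$.

(ii) Put $Q=P'\times[-1,1]$. Choose $b<1$, as close to $1$ as we wish, with $M\subset\{|x_3|<b\}$. Construct $M''$ as in (i), but do not yet remove its double points. Its waists and the necks of its catenoids lie in $\{|x_3|<b\}$. In each of the regions $\pm x_3\ge b$, each $E_i$ therefore consists of finitely many disjoint graphs $x_1=f(x_2,x_3)>\delta/2$. They have small gradient and span the width of $Q$.

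Cut each of these graphs at its own height, with $b<|x_3|<1$, and discard the part beyond. Every cut is an \emph{arc} that avoids $P\times\RR$. Attach along it a horizontal cap that extends beyond $Q$ in the direction of increasing $x_1$. Within each $E_i$, give the graphs with larger $x_1$ the smaller values of $|x_3|$. Then $E_i$ together with its caps is embedded.

Again perform the cuts one at a time and apply Lemma \ref{l:cap}. Keep the new pieces for different arcs in disjoint horizontal slabs inside $\{b<|x_3|<1\}$. The resulting surface lies in $\{|x_3|<1\}$, and its boundary misses $Q$. By Lemma \ref{l:cap}(d), over a neighborhood of $P$ it has the required form and has no double points.

Let $E_i'$ be $E_i$ with its caps and the pieces attached along them. By Lemma \ref{l:cap}(c), Corollary \ref{c:resolve} applies to $E=E_i'$. Use it to make each $E_i'$ embedded in turn. All material added since $M''$ lies in $\{|x_3|>b\}$, so the waists of $M''$ still contain no double points. A last application of Corollary \ref{c:resolve}, to $\bigcup E_i'$, gives $M'$. Over a neighborhood of $P$, all these steps are small perturbations.
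\end{proof}

\subsection{Proof of Theorem \ref{t:slab}}
We may assume that $W=\{|x_3|<1\}$. Let $P=P_0\subset P_1\subset\cdots$ be rectangles that exhaust $\RR^2$, each obtained from the last by moving one side. Starting with $M_0=M$, Corollary \ref{c:extend}(ii) gives embedded compact surfaces $M_k\subset W$ whose boundaries avoid $P_k\times\RR$. Over $P_k$, the surface $M_{k+1}$ consists of a perturbation of $M_k$ and finitely many perturbations of the planes of $\partial W$. All of these perturbations have size at most $\ep_k$ in $C^{k+2}$.

Choose each $\ep_k$ after $M_k$. Make it so small that the sum of all later perturbations keeps the part of each $M_j$ over $P_j$ embedded and inside $W$. A compact subset of $W$ meets new graphs at only finitely many stages. So the $M_k$ converge smoothly to a surface $\Sigma$ that is properly embedded in $W$, and (b) holds.

Over $P_k$, the surface $\Sigma$ consists of a compact part and of graphs that accumulate, smoothly, only on $\partial W$. Hence $\Sigma\cup\partial W$ is closed and has locally bounded curvature in $\RR^3$, which proves (a). For the same reason, the curvatures of the $M_k$ are bounded on compact subsets of $\RR^3$, uniformly in $k$. \qed

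\subsection{Proof of Theorem \ref{t:main}}

\subsubsection{The lamination and the proof of (c)}
Let $p_i$ be a sequence in $S$ in which every point of a countable dense subset occurs infinitely often. (If $S$ is empty, there are no $p_i$.) Inductively choose points $q_i\in B_{1/i}(p_i)$ and open horizontal slabs $W_i\ni q_i$ of thickness less than $1/i$. We require the closed slabs to be disjoint from each other and from the horizontal planes with heights in $\overline{x_3(K)}$. This is possible because $p_i$ lies in none of the earlier closed slabs, and its height is not interior to $\overline{x_3(K)}$.

Take a rectangle whose interior contains the projections of $q_i$ and $B_i(0)$. Over a neighborhood of it, a sufficiently small catenoid with center $q_i$ and vertical axis lies in $W_i$. Apply Theorem \ref{t:slab} to this piece. We get a surface $\Sigma^i\subset W_i$, which is a limit of compact surfaces $M^i_k$, with two properties:
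\begin{enumerate}
\item[(1)] $\Sigma^i$ contains a closed curve of nonzero flux in $B_{1/i}(q_i)$.
\item[(2)] In $B_i(0)\setminus B_{1/i}(q_i)$, the slopes and curvatures of $\Sigma^i$ and of all the $M_k^i$ are at most $1/i$.
\end{enumerate}

Let $\LL$ consist of the $\Sigma^i$ and all horizontal planes outside $\bigcup W_i$, with $S$ removed. It is closed in $\RR^3\setminus S$. A compact set disjoint from $S$ lies in $B_i(0)\setminus B_{1/i}(q_i)$ for all but finitely many $i$. By (2) and Theorem \ref{t:slab}(a), the curvature of $\LL$ is bounded on it. So $\LL$ is a minimal lamination of $\RR^3\setminus S$.

Suppose that $\LL$ extended across some $p\in S$. By (1), a lamination chart around $p$ would contain a closed curve of nonzero flux in a leaf. This curve would lie in a single plaque. A plaque is a minimal disk, so the flux would vanish. This contradiction proves (c).

\subsubsection{The sequence and the proof of (a) and (b)}
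Let $Q_N=[-N,N]^3$. Form an embedded compact surface $\Sigma_N'$, with boundary missing $Q_N$, as the disjoint union of the following pieces.
\begin{itemize}
\item The surfaces $M^i_k$ for $i\le N$, with $k\ge N$ large.
\item Finitely many large horizontal disks, whose heights are $1/N$-dense in $[-N,N]\setminus\bigcup_{i\le N}x_3(\overline{W_i})$.
\item Finitely many truncated catenoids with vertical axes. Their centers lie within $1/N$ of $K$, and come within $1/N$ of every point of $K\cap Q_N$. The heights of the centers are distinct and avoid the heights of the disks and of $\overline{W_1},\dots,\overline{W_N}$.
\end{itemize}
Take the catenoids so small that all the pieces are disjoint and $|A|>N$ on their necks. We also require their slopes and curvatures to be less than $1/N$ at distance more than $1/N$ from their centers.

Then (a) holds for $\Sigma_N'$. On a compact set disjoint from $K$, the curvatures are uniformly bounded, by (2) and the last sentence in the proof of Theorem \ref{t:slab}. In each $W_i$ the surfaces converge to $\Sigma^i$, and each horizontal plane outside $\bigcup W_i$ is a limit of the disks. So (b) holds for $\Sigma_N'$.

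Finally, fix $N$. Exhaust $\RR^3$ by boxes, starting from $Q_N$ and moving one face at a time. Apply Corollary \ref{c:extend}(i) at each step, starting with $\Sigma_N'$, with perturbations that decrease sufficiently fast. The limit is a properly embedded minimal surface $\Sigma_N\subset\RR^3$, as close as we wish to $\Sigma_N'$ in $Q_N$. So (a) and (b) hold for $\Sigma_N$.

After discarding finitely many terms, $\Sigma_N$ is not flat. By the strong half-space theorem \cite{HM}, two disjoint properly immersed minimal surfaces in $\RR^3$ are parallel planes. Hence $\Sigma_N$ is connected. \qed

\end{document}
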